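\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\bq}{\boldsymbol{q}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\bP}{\boldsymbol{P}}
\newcommand{\bW}{\boldsymbol{W}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Short Proofs of Two Formulas for the Mismatch Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The two formulas for the mismatch capacity stated in Somekh-Baruch's 2013 preprint are revisited. The first, an information-spectrum formula for arbitrary channels and metrics, is proved at full strength in a few lines. The second is the Csisz\'ar--Narayan conjecture, which says that the product-space random coding bound is tight for a discrete memoryless channel (DMC). The nine-step argument given for it has a gap, and the conjecture has remained open. We give a short proof for every DMC with a rational metric, by shortening the code and applying the Efron--Stein inequality. We extend the result to all real metrics when the input is binary or some output is reachable from every input, and to almost every real metric on an arbitrary DMC. The remaining null set of metrics is not settled.
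\end{abstract}

\section{Introduction}

A receiver often ranks the codewords by a prescribed metric that differs from the channel likelihood. The largest rate at which an encoder can communicate reliably with such a receiver is called the \emph{mismatch capacity}. For a DMC $W$ with an additive metric $q$ it is denoted $C_q(W)$.

The basic lower bound on $C_q(W)$ is due to Csisz\'ar and K\"orner \cite{CK81} and Hui \cite{Hui83}. Csisz\'ar and Narayan \cite{CN95} showed that it can improve when applied to blocks of channel uses. They conjectured that the best rate obtained in this way, $C_q^{(\infty)}(W)$, equals $C_q(W)$, and they proved this for erasures-only metrics. Other lower and upper bounds are surveyed in \cite{Survey}.

Somekh-Baruch's preprint \cite{SB13} states two formulas for the mismatch capacity. Its Theorem~1 is a general formula in the style of Verd\'u and Han \cite{VH94}. Its Theorem~8 is the Csisz\'ar--Narayan conjecture for bounded metrics. The argument for the latter introduces a slack $\delta>0$ and needs a block length that is large in terms of $\delta$. Its last step removes $\delta$ by continuity at a fixed block length, and this exchange of limits is not justified. Later work treats the conjecture as open \cite{SB18,Survey,Sca26}.

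The closest earlier results are in \cite{SB18}. There, $C_q^{(\infty)}(W)$ is shown to bound the rate of codes of length $n$ in two situations: when the transmitted word wins by a margin proportional to $n$, and when $q$ is rational and the error probability is $o(1/n)$. Molina and Guill\'en i F\`abregas \cite{MG26} recently proved an analogue of the conjecture for a stochastic decoder.

In this paper, both formulas are treated. The general formula is proved without any restriction. That proof is a condensation of the first proof in \cite{SB13}, and we claim no new idea for it. The main contribution concerns the DMC. We replace the code concatenation, the auxiliary channels and the slack of \cite{SB13} by one observation: if all codewords agree in a coordinate, then the noise in that coordinate cannot affect the decoder. Fixing $o(n)$ well-chosen coordinates makes the expected amount by which the transmitted word loses tend to zero. This proves the conjecture for rational metrics, with no assumption on how fast the error probability decays. Two further short arguments cover wide classes of real metrics. We do not obtain \cite[Theorem~8]{SB13} for every real metric on every DMC.

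Sections \ref{sc:notation} and \ref{sc:prelim} contain notation and definitions. The general formula is proved in Section \ref{sc:general}, and the formula for the DMC in Section \ref{sc:dmc}. Section \ref{sc:real} deals with real-valued metrics, and Section \ref{sc:conclusion} specifies the case that is left open.

\section{Notation}\label{sc:notation}

Random vectors are written $X^n,Y^n$, their values $\bx,\by$, and the underlying alphabets $\calX,\calY$. For $S\subseteq\{1,\dots,n\}$, the restriction of $\bx$ to $S$ is $\bx_S$, and $S+i$ stands for $S\cup\{i\}$. Two words have the same \emph{type} if one is a permutation of the other. Logarithms are natural. For real random variables $Z_n$,
\[
p\text{-}\liminf Z_n=\sup\{\alpha:\ \Pr\{Z_n<\alpha\}\to0\}.
\]

\section{Preliminaries}\label{sc:prelim}

A general channel $\bW$ is a sequence of conditional distributions $W^{(n)}$ from $\calX^n$ to $\calY^n$. As in \cite{SB13}, the alphabets are finite or countable. A metric sequence $\bq$ consists of functions $q_n:\calX^n\times\calY^n\to\mathbb{R}$. A codebook assigns words of $\calX^n$ to $M$ equiprobable messages. When $X^n$ is sent and $Y^n$ is received, an \emph{error} occurs if the word $\bx'$ of some other message satisfies $q_n(\bx',Y^n)\ge q_n(X^n,Y^n)$.

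\begin{definition}\label{df:capacity}
A sequence of codebooks of lengths $n=1,2,\dots$ and sizes $M_n$ has rate $\liminf\frac1n\log M_n$. It is \emph{reliable} if its average error probability tends to zero. The mismatch capacity $C_{\bq}(\bW)$ is the supremum of the rates of reliable sequences.
\end{definition}

By a diagonal argument, this agrees with the definition through $\epsilon$-achievable rates in \cite{SB13}. Deleting codewords never harms those that remain, which gives two standard reductions. First, a message that shares its word with another is always in error. Deleting all such messages from a reliable sequence preserves its rate and its reliability, so codebooks may be taken to be sets. Second, keeping the better half of each codebook makes the maximal error probability tend to zero.

For a DMC, the alphabets are finite and
\[
W^n(\by|\bx)=\prod_{i=1}^nW(y_i|x_i),\qquad q_n(\bx,\by)=\sum_{i=1}^nq(x_i,y_i),
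\]
where $|q|\le B$ for some $B>0$. Note that $q_n$ is not divided by $n$. The product-space bound is
\begin{equation}\label{eq:LM}
C_q^{(\infty)}(W)=\sup_{n\ge1}C_q^{(n)}(W),\qquad
C_q^{(n)}(W)=\frac1n\sup_{P}\ \min\ I(\tilde X^n;\tilde Y^n).
\end{equation}
Here $P$ is a distribution on $\calX^n$ and $(X^n,Y^n)\sim P\times W^n$. The minimum is over all pairs such that $\tilde X^n$ has the law of $X^n$, $\tilde Y^n$ has the law of $Y^n$, and $\E q_n(\tilde X^n,\tilde Y^n)\ge\E q_n(X^n,Y^n)$.

Beyond textbook facts, two published results are used. The first is the random coding bound \cite{CK81,Hui83,CN95}, which is also quoted without proof in \cite{SB13}:
\begin{equation}\label{eq:direct}
C_q(W)\ge C_q^{(\infty)}(W).
\end{equation}
The second is the Efron--Stein inequality \cite{ES81}, \cite[Theorem~3.1]{BLM}. If $f,g_1,\dots,g_n$ are bounded functions of independent random variables $Y_1,\dots,Y_n$, and $g_i$ does not depend on $Y_i$, then
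\begin{equation}\label{eq:ES}
\Var f\le\sum_{i=1}^n\E(f-g_i)^2 .
\end{equation}

\section{The General Formula for the Mismatch Capacity}\label{sc:general}

Let $\bP=\{P^{(n)}\}$ be a sequence of input distributions and let $(X^n,Y^n)\sim P^{(n)}\times W^{(n)}$. Define
\[
\Phi_n=P^{(n)}\{\bx':\ q_n(\bx',Y^n)\ge q_n(X^n,Y^n)\},\qquad
\underline K_{\bq}(\bP,\bW)=p\text{-}\liminf\ \frac1n\log\frac1{\Phi_n}.
\]

\begin{theorem}[{\cite[Theorem~1]{SB13}}]\label{th:general}
For every channel $\bW$ and every metric sequence $\bq$,
\[
C_{\bq}(\bW)=\sup_{\bP}\underline K_{\bq}(\bP,\bW).
\]
The supremum is unchanged if each $P^{(n)}$ is required to be uniform on its support.
\end{theorem}

\begin{proof}
For the converse part, take a reliable sequence and let $P^{(n)}$ be uniform on its $n$th codebook. Correct decoding means that $\Phi_n=1/M_n$. This has probability tending to one, so $\underline K_{\bq}(\bP,\bW)\ge\liminf\frac1n\log M_n$.

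For the direct part, let $0<R<\alpha<\underline K_{\bq}(\bP,\bW)$, and draw $M=\lceil e^{nR}\rceil$ words independently from $P^{(n)}$. Given $(X^n,Y^n)$, each of the other $M-1$ words causes an error with probability $\Phi_n$. Hence some codebook has error probability at most $\Pr\{\Phi_n>e^{-n\alpha}\}+e^{n(R-\alpha)}$, which tends to zero.
\end{proof}

\section{The Mismatch Capacity of the DMC}\label{sc:dmc}

\begin{definition}
For $\gamma>0$, a \emph{$\gamma$-error} occurs if the word $\bx'$ of some other message satisfies $q_n(\bx',Y^n)>q_n(X^n,Y^n)-\gamma$. The capacity $C_{q,\gamma}(W)$ is obtained from Definition \ref{df:capacity} by replacing errors with $\gamma$-errors.
\end{definition}

\begin{theorem}\label{th:dmc}
For every DMC $W$, every real metric $q$ and every $\gamma>0$,
\begin{equation}\label{eq:main}
C_{q,\gamma}(W)\le C_q^{(\infty)}(W).
\end{equation}
In particular, if $q$ takes rational values, then $C_q(W)=C_q^{(\infty)}(W)$.
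\end{theorem}

We make three comments before the proof.
\begin{itemize}
\item The second assertion follows from (\ref{eq:direct}) and (\ref{eq:main}). Indeed, if all values of $q$ are integer multiples of $\gamma$, then errors and $\gamma$-errors coincide.
\item The margin $\gamma$ does not grow with $n$. In these units, the margin required in \cite{SB18} is linear in $n$.
\item Lemma \ref{lm:dual} below is the easy half of the known dual form of (\ref{eq:LM}) \cite{MKLS94}, and the choice of $s$ in Step~4 comes from \cite{SB18}. Greedy selection of coordinates is familiar from the wringing method \cite{Dueck,Ahlswede} and from the study of influential coalitions \cite{KKL}. The new part is the combination of shortening with (\ref{eq:ES}) in Steps 1--3.
\end{itemize}

\begin{lemma}\label{lm:dual}
Let $X^n$ be uniform on a set $\calD\subseteq\calX^n$, and let $Y^n$ be the channel output. For every $s\ge0$,
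\[
nC_q^{(n)}(W)\ge\log|\calD|-\E\log\sum_{\bx'\in\calD}e^{s[q_n(\bx',Y^n)-q_n(X^n,Y^n)]}.
\]
\end{lemma}

\begin{proof}
Put $Z(\by)=\sum_{\bx'\in\calD}e^{sq_n(\bx',\by)}$, so that $e^{sq_n(\cdot,\by)}/Z(\by)$ is a distribution on $\calD$. Entropy is at most cross-entropy, so every pair allowed in (\ref{eq:LM}) satisfies
\[
H(\tilde X^n|\tilde Y^n)\le\E\log Z(\tilde Y^n)-s\,\E q_n(\tilde X^n,\tilde Y^n)
\le\E\log Z(Y^n)-s\,\E q_n(X^n,Y^n).
\]
Subtract this from $H(\tilde X^n)=\log|\calD|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:dmc}]
Let $\calC\subseteq\calX^n$ consist of $M$ words, each having $\gamma$-error probability at most $\epsilon\in(0,\frac12]$. We show that for every integer $k\ge1$,
\begin{equation}\label{eq:finite}
nC_q^{(n)}(W)\ge\Big(1-\frac{8B\epsilon n}{\gamma k}\Big)\log M-k\log|\calX|-\log2 .
\end{equation}
This suffices. Given a sequence of codebooks with vanishing $\gamma$-error probability, the two reductions of Section \ref{sc:prelim} yield such codebooks with the same rate and with $\epsilon\to0$. Taking $k=\lceil n\sqrt\epsilon\,\rceil$ and dividing by $n$ then gives (\ref{eq:main}).

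Throughout, $X^n$ is uniform on $\calC$ and $Y^n$ is the channel output.

\medskip\noindent\textbf{Step 1: Shortening.}
A set $S$ of coordinates partitions $\calC$ into at most $|\calX|^{|S|}$ classes $\calC_S(\bx)=\{\bx'\in\calC:\bx'_S=\bx_S\}$. With $\max\emptyset=-\infty$, put
\begin{equation}\label{eq:F}
F_S(\bx,\by)=\max_{\bx'\in\calC_S(\bx)\setminus\{\bx\}}\big[q_n(\bx',\by)-q_n(\bx,\by)\big].
\end{equation}
Enlarging $S$ removes competitors, so it cannot increase $F_S$. Moreover, $F_{S+i}$ does not depend on $y_i$, because all its competitors have $x'_i=x_i$. Therefore
\begin{equation}\label{eq:key}
F_{S+i}(\bx,\by)\le F_S(\bx,\by')\quad\text{whenever $\by$ and $\by'$ agree outside coordinate $i$.}
\end{equation}
Define $f_S=\max\{0,F_S+\gamma\}$ and $m(S)=\E f_S(X^n,Y^n)$.

\medskip\noindent\textbf{Step 2: Two bounds on a variance.}
Condition on $X^n=\bx$, so that $Y_1,\dots,Y_n$ are independent. The event $f_S>0$ implies a $\gamma$-error, so it has probability at most $\epsilon$. The Cauchy--Schwarz inequality gives $(\E_{\bx}f_S)^2\le\epsilon\,\E_{\bx}f_S^2$. As $\epsilon\le\frac12$, it follows that
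\[
(\E_{\bx}f_S)^2\le2\epsilon\Var_{\bx}f_S .
\]
Let $g_i$ be the minimum of $f_S$ over the value of $y_i$. Changing $y_i$ moves each difference in (\ref{eq:F}) by at most $4B$, so $0\le f_S-g_i\le4B$. Also $g_i\ge f_{S+i}$ by (\ref{eq:key}). Thus (\ref{eq:ES}) gives
\[
\Var_{\bx}f_S\le4B\sum_{i=1}^n\E_{\bx}(f_S-f_{S+i}).
\]
Combining the two bounds, averaging over $\bx$ and using Jensen's inequality, we obtain
\begin{equation}\label{eq:drop}
m(S)^2\le8B\epsilon\sum_{i=1}^n\big[m(S)-m(S+i)\big].
\end{equation}

\medskip\noindent\textbf{Step 3: Choosing the coordinates.}
By (\ref{eq:drop}), some $i$ satisfies $m(S)-m(S+i)\ge m(S)^2/(8B\epsilon n)$. For this $i$, either $m(S+i)=0$ or
\[
\frac1{m(S+i)}-\frac1{m(S)}\ge\frac{m(S)-m(S+i)}{m(S)^2}\ge\frac1{8B\epsilon n}.
\]
Starting from the empty set and making at most $k$ such choices, we reach a set $S$ with
\begin{equation}\label{eq:S}
|S|\le k,\qquad m(S)\le\frac{8B\epsilon n}{k}.
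\end{equation}

\medskip\noindent\textbf{Step 4: Evaluating the bound.}
Take $s=(\log M)/\gamma$. For all $\bx\in\calC$ and all $\by$,
\[
\sum_{\bx'\in\calC_S(\bx)}e^{s[q_n(\bx',\by)-q_n(\bx,\by)]}
\le1+Me^{s[f_S(\bx,\by)-\gamma]}\le2e^{sf_S(\bx,\by)}.
\]
Apply Lemma \ref{lm:dual} to each class $\calD$, and average with weights $|\calD|/M$. The average of $\log|\calD|$ is $H(X^n|X_S)\ge\log M-k\log|\calX|$. Hence
\[
nC_q^{(n)}(W)\ge\log M-k\log|\calX|-\log2-s\,m(S),
\]
and (\ref{eq:finite}) follows from (\ref{eq:S}).
\end{proof}

\section{Real-Valued Metrics}\label{sc:real}

When $q$ is not rational, the transmitted word may win by an arbitrarily small amount. In this section, shortening is used once more to remove such near ties. For $a,b\in\calX$, let
\[
d(a,b)=\min_{c:\ W(c|a)>0}\big[q(a,c)-q(b,c)\big].
\]
Then $\sum_id(x_i,x'_i)$ is the smallest possible lead of $\bx$ over $\bx'$ when $\bx$ is sent.

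\begin{definition}
The pair $(W,q)$ \emph{has a gap} if there is $\gamma>0$ such that $\sum_{i=1}^nd(x_i,x'_i)\notin(0,\gamma)$ for all $n$ and all $\bx,\bx'\in\calX^n$ of the same type.
\end{definition}

\begin{theorem}\label{th:gap}
If $(W,q)$ has a gap, then $C_q(W)=C_q^{(\infty)}(W)$. In particular, this equality holds for a real metric $q$ in each of the following cases:
\begin{enumerate}
\item some output $c$ has $W(c|a)>0$ for every input $a$;
\item the input alphabet is binary;
\item $d(a,b)\ge0$ for all $a,b$, as for the erasures-only metric.
\end{enumerate}
\end{theorem}

The proof counts pivotal coordinates, in the manner of the Margulis--Russo formula \cite{Russo}.

\begin{proof}
We first check the three cases. In the first, $d(a,b)\le q(a,c)-q(b,c)$, so the sum is at most zero for words of the same type. In the second, the sum is an integer multiple of $d(0,1)+d(1,0)$. In the third, a positive sum is at least the smallest positive value of $d$.

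Now let $\gamma$ witness the gap. Decrease it, if necessary, so that any two distinct numbers of the form $q(a,c)-q(b,c)$ differ by at least $\gamma$. By (\ref{eq:direct}) and (\ref{eq:main}), it is enough to show that $C_q(W)\le C_{q,\gamma}(W)$.

Take a reliable sequence with maximal error probability at most $\epsilon=\epsilon_n$, where $0<\epsilon_n\to0$. In each codebook keep only the words of the most frequent type. There are polynomially many types, so the rate is unchanged. Let $\calC$ be the resulting codebook and $M$ its size. Let $X^n$ be uniform on $\calC$, and define $F_S$ by (\ref{eq:F}).

Put $k=\lceil n\sqrt\epsilon\,\rceil$ and $p(S)=\Pr\{F_S(X^n,Y^n)\ge0\}$. Starting from the empty set, add a coordinate as long as one exists that lowers $p$ by more than $\epsilon/k$. Since $p(\emptyset)\le\epsilon$, this ends at a set $S$ with $|S|\le k$ and
\begin{equation}\label{eq:stop}
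p(S)-p(S+i)\le\epsilon/k\quad\text{for all }i.
\end{equation}

Suppose that $W^n(\by|\bx)>0$ and $-\gamma<F_S(\bx,\by)<0$, and let $\bx'$ attain the maximum in (\ref{eq:F}). The lead of $\bx$ over $\bx'$ lies in $(0,\gamma)$, so it is not equal to $\sum_id(x_i,x'_i)$. Hence $q(x_i,y_i)-q(x'_i,y_i)$ exceeds $d(x_i,x'_i)$ for some $i$, and it does so by at least $\gamma$. Replacing $y_i$ by an output that attains $d(x_i,x'_i)$ therefore makes $F_S$ nonnegative.

Let $w$ be the smallest positive entry of $W$, and let $Y^{n,i}$ be $Y^n$ with its $i$th symbol redrawn from $W(\cdot|X_i)$. Then
\begin{align*}
w\Pr\{-\gamma<F_S(X^n,Y^n)<0\}
&\stackrel{(a)}{\le}\sum_{i=1}^n\Pr\{F_S(X^n,Y^n)<0\le F_S(X^n,Y^{n,i})\}\\
&\stackrel{(b)}{\le}\sum_{i=1}^n\Pr\{F_{S+i}(X^n,Y^{n,i})<0\le F_S(X^n,Y^{n,i})\}\\
&\stackrel{(c)}{=}\sum_{i=1}^n\big[p(S)-p(S+i)\big],
\end{align*}
where $(a)$ follows from the preceding paragraph, $(b)$ follows from (\ref{eq:key}), and $(c)$ holds because $F_{S+i}\le F_S$ and $(X^n,Y^{n,i})$ has the law of $(X^n,Y^n)$. By (\ref{eq:stop}), the last sum is at most $\sqrt\epsilon$. Thus
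\[
\Pr\{F_S(X^n,Y^n)>-\gamma\}\le\epsilon',\qquad\text{where }\epsilon'=\epsilon+\sqrt\epsilon/w.
\]

The classes $\calC_S(\bx)$ with fewer than $M/(2|\calX|^k)$ words together hold less than half of $\calC$. So one of the other classes, used as a codebook, has average $\gamma$-error probability at most $2\epsilon'$. Since $\epsilon'\to0$ and $k=o(n)$, this gives $C_q(W)\le C_{q,\gamma}(W)$.
\end{proof}

The next theorem needs no assumption on the channel. It is proved in the Appendix.

\begin{theorem}\label{th:ae}
For every DMC $W$, the equality $C_q(W)=C_q^{(\infty)}(W)$ holds for Lebesgue-almost every $q\in\mathbb{R}^{\calX\times\calY}$.
\end{theorem}

\section{Conclusion}\label{sc:conclusion}

The general formula of \cite{SB13} has been proved in full. The product-space formula for the DMC has been derived from the single inequality (\ref{eq:drop}) for rational metrics, and extended to every pair $(W,q)$ that has a gap.

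This falls short of the conjecture for all real metrics. A counterexample would need at least three inputs, a channel in which every output is impossible for some input, and an irrational metric lying in a null set. The obstacle is a competitor whose smallest possible deficit is positive but tiny. No change of the output turns such a near tie into an error, so the proof of Theorem \ref{th:gap} does not detect it.

\appendix[Proof of Theorem \ref{th:ae}]

Fix $\theta\in(0,\frac12)$ and put
\[
V(y|x)=W(y|x)+\theta,\qquad \ell(x,y)=\log V(y|x),\qquad \rho=\log(1+\theta|\calY|).
\]
The function $\ell$ is not identically zero. We claim that for every $q$ and every $\eta>0$,
\begin{equation}\label{eq:perturb}
C_{q+\eta\ell}^{(\infty)}(W)\ge C_q(W)-\rho .
\end{equation}

Let $\calC$ have $M$ words and error probability $\epsilon$ under $q$, and let $X^n$ be uniform on $\calC$. The quantity $\max_{\bx'\in\calC}[q_n(\bx',Y^n)-q_n(X^n,Y^n)]$ is zero when decoding is correct, and it never exceeds $2Bn$. Apply Lemma \ref{lm:dual} to the metric $q+\eta\ell$ with $s=1/\eta$. Since $V\ge W$,
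\begin{align*}
nC_{q+\eta\ell}^{(n)}(W)
&\ge\log M-\frac{2Bn\epsilon}{\eta}-\E\log\frac{\sum_{\bx'\in\calC}V^n(Y^n|\bx')}{W^n(Y^n|X^n)}\\
&=\log M-\frac{2Bn\epsilon}{\eta}-H(X^n|Y^n)-\E\log\frac{\sum_{\bx'\in\calC}V^n(Y^n|\bx')}{\sum_{\bx'\in\calC}W^n(Y^n|\bx')}.
\end{align*}
The last expectation is at most $n\rho$ by Jensen's inequality, because $\sum_{\by}V^n(\by|\bx')=e^{n\rho}$. By Fano's inequality, $H(X^n|Y^n)\le\log2+\epsilon\log M$. Dividing by $n$ and passing to the limit along a reliable sequence proves (\ref{eq:perturb}).

Let $\calE_\theta=\{q:\ C_q(W)>C_q^{(\infty)}(W)+2\rho\}$. If $q$ and $q+\eta\ell$ both lie in $\calE_\theta$ and $\eta>0$, then (\ref{eq:perturb}) gives $C_{q+\eta\ell}(W)>C_q(W)+\rho$. All capacities lie in $[0,\log|\calX|]$, so every line parallel to $\ell$ meets $\calE_\theta$ in finitely many points.

It remains to check measurability. Let $M^*(n,\epsilon,q)$ be the largest size of a set of words with error probability at most $\epsilon$. As a function of $q$, it is constant on each face of a finite hyperplane arrangement. Hence $C_q(W)=\inf_{j\ge2}\liminf_n\frac1n\log M^*(n,1/j,q)$ is a Borel function of $q$. For fixed $P$, the minimum in (\ref{eq:LM}) is lower semicontinuous in $q$ by compactness, and therefore so is $C_q^{(\infty)}(W)$. Thus $\calE_\theta$ is a Borel set, and it is null by Fubini's theorem. By (\ref{eq:direct}), every $q$ with $C_q(W)\ne C_q^{(\infty)}(W)$ belongs to $\calE_{1/j}$ for some integer $j\ge3$. \hfill$\square$

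\end{document}
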